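\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Sc}{\mathcal S}
\newcommand{\V}{\mathbf V}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}

\title{Universality of Batchelor's law for passively advected scalars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Batchelor predicted in 1959 that a passive scalar stirred by a smooth incompressible flow carries equal $L^2$ mass in every octave of wavenumbers. Blumenthal and Huynh showed that the mode-wise form of this law can fail, and asked whether its sum over exponentially growing shells is universal.

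We find the universal form of the law for stationary incompressible $C^2$ flows on the torus, deterministic or random, in every dimension. With no assumption of mixing or hyperbolicity, an advected scalar splits into orthogonal parts whose logarithmic wavenumbers grow at fixed speeds, each equal to zero or to a Lyapunov exponent. This yields Batchelor's law with its exact constant, up to the diffusive scale, both cumulatively and on all but a small proportion of wide shells. Exponential mixing is used only to pass to the stationary state. An example shows that exceptional shells do occur and that our bound on their mass is optimal. For mixing flows in two dimensions we also find the angular distribution of Fourier mass and the exact constant for a steady source.
\end{abstract}

\section{Introduction}

Consider a scalar $g(t,x)$ on $\T^d\cong[0,1)^d$, $d\ge2$, which is carried by a divergence-free velocity field $u$, diffuses, and is fed by a mean-zero source $S$:
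\begin{equation}\label{eq:pde}
\partial_t g+u\cdot\nabla g=\kappa\Delta g+S .
\end{equation}
We write $\hat g(k)$ for the coefficient of $e_k(x)=e^{2\pi ik\cdot x}$ and $\|\cdot\|$ for the $L^2$ norm. The symbols $\Pi_{\le N}$, $\Pi_{[R,R')}$ and so on denote the projections to the modes with $|k|$ in the indicated range.

In the \emph{Batchelor regime}, $u$ and $S$ are spatially regular, statistically stationary in time, and independent of the small diffusivity $\kappa$. Batchelor \cite{Bat} predicted that $\E|\hat g(k)|^2\approx|k|^{-d}$ for $1\ll|k|\ll\kappa^{-1/2}$. He also predicted the constant. If the source injects $L^2$ mass at unit rate, and $\lambda$ is the effective compression rate of the flow, then
\begin{equation}\label{eq:shell}
\E\|\Pi_{[R,LR)}g\|^2\simeq\frac{\log L}{\lambda}.
\end{equation}

Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS1} proved the cumulative bounds $\E\|\Pi_{\le N}g\|^2\approx\log N$ for flows that mix exponentially, uniformly in $\kappa$. Blumenthal and Huynh \cite{BH} showed that the mode-wise law fails for perturbations of CAT maps. For these maps they proved \eqref{eq:shell} up to a bounded error, below a wavenumber which depends on the size of the perturbation. They asked whether such an exponential shell law is universal \cite[Section 2.5]{BH}, and identified the obstacle. At time $n$, a packet of scalar is only known to lie above a wavenumber set by the mixing rate and below one set by the maximal stretching rate, and these two rates do not match.

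This paper shows that the packet nevertheless travels at well-defined speeds, for every flow. These speeds determine the spectrum.

\subsection{Statement of results}

As in \cite{BH}, we state our results for pulsed diffusions, but we allow the map to change in a stationary way. Theorems \ref{thm:speed}--\ref{thm:stationary} hold equally for \eqref{eq:pde} with a white-in-time source; see Section \ref{sec:cont}.

Let $(\Omega,\P,\theta)$ be an invertible ergodic system, and let $f_n=f_{\theta^n\omega}$, $n\in\Z$, be volume-preserving $C^2$ diffeomorphisms of $\T^d$. A single map is the case where $\Omega$ is a point. Our only standing assumption is
\[
\Lambda:=\E\log K(f_1)<\infty,\qquad K(f):=\max\{2,\|Df^{\pm1}\|_\infty,\|D^2f^{\pm1}\|_\infty\}.
\]
Put $\Lc_f\phi=\phi\circ f^{-1}$ and $\Lc_{f,\kappa}=e^{\kappa\Delta}\Lc_f$. For $m\le n$ write
\[
f^{m,n}=f_n\circ\dots\circ f_{m+1},\qquad \Lc^{m,n}_\kappa=\Lc_{f_n,\kappa}\cdots\Lc_{f_{m+1},\kappa},\qquad \Lc^{m,n}=\Lc^{m,n}_0 ,
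\]
and let $f^{n,m}=(f^{m,n})^{-1}$ and $f^n=f^{0,n}$. For an initial datum $\phi$ we abbreviate $\phi_n=\Lc^{0,n}\phi$.

Wavevectors evolve by the matrices $A_n(x)=(D_xf^n)^{-T}$. Their Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$, which may depend on $(\omega,x)$, are the negatives of the Lagrangian exponents. We call them simply \emph{the exponents}. They are constant if the skew product $\Theta(\omega,x)=(\theta\omega,f_1(x))$ is ergodic.

\begin{theorem}[Cascade speeds]\label{thm:speed}
For almost every $\omega$ there is a self-adjoint operator $\V=\int s\,dQ_s$ on $L^2(\T^d)$, with $0\le\V\le\Lambda$, such that
\begin{equation}\label{eq:speed}
\lim_{n\to\infty}\big\|\Pi_{\le e^{sn}}\phi_n-(Q_s\phi)_n\big\|=0
\end{equation}
for every $\phi\in L^2$ and every $s>0$ at which $s\mapsto Q_s\phi$ is continuous. Moreover:
\begin{itemize}
\item[(a)] Every nonzero point of the spectrum of $\V$ lies in the essential range of one of the exponents, and $\|\V\|=\operatorname{ess\,sup}_x\lambda_1$.
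\item[(b)] Each $Q_s$, $s\ge0$, is a conditional expectation. If $\phi=Q_s\phi$, there is a set of full volume on which $\phi(x)=\phi(y)$ whenever $\limsup_n\frac1n\log\dist(f^nx,f^ny)<-s$.
\end{itemize}
\end{theorem}

Thus the law of $\frac1n\log^+|k|$ under the weights $|\widehat{\phi_n}(k)|^2$ converges to the spectral measure of $\phi$ for $\V$. By (a), some scalar cascades at a positive speed if and only if there is Lagrangian chaos. Several speeds can coexist, as they do for a product of two different CAT maps. Example \ref{ex:surface} computes $\V$ for every area-preserving $C^2$ diffeomorphism of $\T^2$.

Now fix a bounded mean-zero source $b$ with $\|b\|=1$. Let $(\eta_n)$ be IID with mean zero and variance one, independent of $\omega$, and define the driven scalar by
\[
g_0=0,\qquad g_{n+1}=\Lc_{f_{n+1},\kappa}\,g_n+\eta_{n+1}b .
\]
Let $\varrho$ be the expectation of the spectral measure of $b$ for $\V$, and set
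\[
\beta(\sigma)=\int_{(\sigma,\infty)}\frac{d\varrho(\lambda)}{\lambda}.
\]

\begin{theorem}[Batchelor's law without mixing]\label{thm:transient}
Let $0<a_0<a$. Let $T,N\to\infty$ with $\frac1T\log N\to a$, and let $\kappa$ vary arbitrarily in $[0,N^{-2}]$. Then
\begin{gather}
\frac1T\,\E\|\Pi_{\le N}g_T\|^2\longrightarrow\varrho(\{0\})+\int_0^a\beta(\sigma)\,d\sigma,\label{eq:cumT}\\
\lim_{L\to\infty}\limsup_{T\to\infty}\frac1T\sum_{\ell:\ e^{a_0T}\le L^\ell\le N/L}\Big|\E\|\Pi_{[L^\ell,L^{\ell+1})}g_T\|^2-\beta\Big(\frac{\ell\log L}{T}\Big)\log L\Big|=0.\label{eq:shellT}
\end{gather}
\end{theorem}

The sum has about $(a-a_0)T/\log L$ terms, so the error is small compared with $\log L$ on all but a small proportion of the shells. In words, the part of the source with speed $\lambda>0$ fills the wavenumbers below $\min\{e^{\lambda T},\kappa^{-1/2}\}$ according to \eqref{eq:shell}. The part with speed zero stays at subexponential wavenumbers.

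For $\kappa>0$ let $g=\sum_{n\ge0}\eta_{-n}\Lc^{-n,0}_\kappa b$ be the statistically stationary scalar. To describe it we use the hypothesis of \cite{BBPS1,BH}: for some $C,\gamma>0$ and all small $\kappa\ge0$,
\begin{equation}\label{eq:M}\tag{M}
\E\|\Lc^{0,n}_\kappa b\|_{H^{-1}}^2\le Ce^{-2\gamma n},\qquad n\ge0 .
\end{equation}

\begin{theorem}[The stationary spectrum]\label{thm:stationary}
Assume \eqref{eq:M} and put $C_B=\beta(0)$. Then $\Lambda^{-1}\le C_B\le\gamma^{-1}$, and the following hold as $N\to\infty$, uniformly in $0<\kappa\le N^{-2}$.
\begin{itemize}
\item[(i)] $\E\|\Pi_{\le N}g\|^2=(C_B+o(1))\log N$.
\item[(ii)] $\displaystyle\lim_{L\to\infty}\limsup_{N\to\infty}\frac1{\log N}\sum_{\ell\ge0:\ L^{\ell+1}\le N}\Big|\E\|\Pi_{[L^\ell,L^{\ell+1})}g\|^2-C_B\log L\Big|=0$.
\item[(iii)] Let $d=2$ and let $\Theta$ be ergodic. Then $C_B=1/\lambda_1$. If $E^+(\omega,x)$ is the Oseledets line of $A_n$ for $\lambda_1$, then for every continuous function $\alpha$ on the projective line,
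\[
\frac1{\log N}\sum_{0<|k|\le N}\alpha(k)\,\E|\hat g(k)|^2\longrightarrow\frac1{\lambda_1}\,\E\int_{\T^2}\alpha(E^+(\omega,x))\,dx .
\]
\end{itemize}
\end{theorem}

Part (iii) gives a general explanation of the angular sparsity found in \cite{BH,BC}: the mode-wise law can hold only if the law of $E^+$ has a density bounded above and away from zero.

The CAT map, whose spectrum is a sequence of pulses, shows that the limit $L\to\infty$ in (ii) is necessary. By (i), the mass of any single shell at radius $N$ is $o(\log N)$. Our next result shows that nothing better is true for every shell, even under the strongest mixing hypothesis.

\begin{theorem}[Exceptional shells]\label{thm:counter}
Let $F$ be a positive function with $F(N)=o(\log N)$. There is a stationary ergodic sequence $(f_n)$, taking values in a finite set of automorphisms of $\T^3$, with the following properties. For every realization, all $\kappa\ge0$, all $m\le n$ and all mean-zero $\phi$,
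\[
\|\Lc^{m,n}_\kappa\phi\|_{H^{-1}}\le Ce^{-(n-m)}\|\phi\|_{H^2}.
\]
Yet for $b=e_{k_0}$, $k_0\neq0$, and every $L>1$,
\[
\limsup_{\ell\to\infty}\ \frac1{F(L^\ell)}\lim_{\kappa\to0}\E\|\Pi_{[L^\ell,L^{\ell+1})}g\|^2=\infty .
\]
\end{theorem}

Theorems \ref{thm:stationary} and \ref{thm:counter} answer the question of \cite{BH} in the class of stationary sequences of maps. We do not know whether exceptional shells can occur for a single exponentially mixing map.

Our last result concerns a steady source, where packets injected at different times interfere. As in \cite{LM,BC}, we take $\kappa=0$ here.

\begin{theorem}[Steady sources]\label{thm:steady}
Suppose that the exponents are constant and take exactly one positive value $\lambda$, as for a chaotic ergodic flow on $\T^2$. Let $b$ be smooth and real, and assume \eqref{eq:M} for $\kappa=0$. Put
\[
S_n=\sum_{0\le j<n}\Lc^{-j,0}b,\qquad g=\lim_nS_n\ \text{ in }L^2(\Omega;H^{-1}),\qquad\sigma^2=1+2\sum_{n\ge1}\E\langle b_n,b\rangle .
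\]
If the functions $S_n^2/n$ are uniformly integrable on $\Omega\times\T^d$, then
\[
\E\|\Pi_{\le N}g\|^2=\Big(\frac{\sigma^2}{\lambda}+o(1)\Big)\log N .
\]
\end{theorem}

The uniform integrability holds whenever $S_n/\sqrt n$ obeys the central limit theorem with variance $\sigma^2$. Example \ref{ex:pierre} applies the theorem to Pierrehumbert's flow at every amplitude.

\subsection{Discussion and comments on previous work}

The transport of wave packets along rays, and the role of the Lyapunov exponent in \eqref{eq:shell}, are familiar in physics; see \cite{AFOG,CFKL}. The difficulty in a proof is that ray approximations are directly valid only for a small multiple of the logarithm of the wavenumber. We must follow the scalar for all time, with no uniform cone fields and no rate in Oseledets' theorem.

The rigorous results \cite{BBPS1,BH,CR} rest on exponential mixing. For general flows they give two-sided bounds with unmatched constants. Cooperman and Rowan \cite{CR} obtain such bounds on annuli of constant width, for most radii. Their annuli are much thinner than our shells, and neither result contains the other. Bru\`e, Colombo and Johansson \cite{BCJ} bound asymptotic mixing rates and regularity growth by Lyapunov exponents for much rougher flows. Steady sources were treated by Liss and Mattingly \cite{LM} for a Lipschitz flow, which our results do not cover, and by Blumenthal and Cooperman \cite{BC} for Pierrehumbert's flow. Both papers work at large amplitude and prove two-sided bounds.

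Several of our tools are borrowed. The operator $\V$ is modelled on the asymptotic velocity of quantum scattering theory \cite{DG}. Our phase-space measures are a variant of the wave packet transform of \cite{CF}, and refine the spectral distributions of \cite{BH}. Microlocal methods for transfer operators appear in \cite{FRS,BFPS}. The proof of Theorem \ref{thm:speed}(b) is a Hopf argument in the style of \cite{Cou}, and the stochastic realization of diffusion is used as in \cite[Appendix A]{BH}.

The main point is a convexity property. Over a typical tracer, the logarithm of \emph{every} wavevector is a convex function of time up to a sublinear error, so a ray that is fast stays fast. The ray approximation has exponentially small errors on each window $[n,(1+c)n]$, and these errors are summable. Nonuniformity is handled by restricting the \emph{initial datum} to a Pesin-type set, which is possible because transport carries supports exactly.

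\subsection*{Plan for the paper}

Section \ref{sec:back} collects background, with one proof deferred to Appendix \ref{app}. Theorem \ref{thm:speed} is proved in Section \ref{sec:speed}, and Theorems \ref{thm:transient} and \ref{thm:stationary} in Section \ref{sec:law}. Sections \ref{sec:steady} and \ref{sec:counter} treat Theorems \ref{thm:steady} and \ref{thm:counter}.

\section{Background}\label{sec:back}

\noindent{\bf Some notation.} Constants $C$ may change from line to line. When $C$ appears as an exponent, it depends only on $d$. Volume is written $|Y|$, and $\chi(t)=\min\{1,\max\{t,0\}\}$. Fix a smooth $p:\R^d\to[0,1]$, equal to $1$ on $|\xi|\le\frac12$ and vanishing for $|\xi|\ge1$. Let $P_R$ be the Fourier multiplier $p(k/R)$. It is bounded on $L^\infty$ uniformly in $R$.

\medskip
\noindent{\bf Setup.} Let $K_{m,n}=\prod_{m<j\le n}K(f_j)$. The chain rule gives $\|Df^{m,n}\|_\infty,\|Df^{n,m}\|_\infty\le K_{m,n}$ and $K(f^{m,n})\le K_{m,n}^3$ for $m<n$. By the ergodic theorem, almost surely
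\begin{equation}\label{eq:birk}
\log K_{m,n}=\Lambda(n-m)+o(n)\quad\text{uniformly in }0\le m\le n .
\end{equation}
Independence and stationarity give, for every Fourier projection $\Pi$ and $T\le\infty$ (with $g_\infty=g$),
\begin{equation}\label{eq:ito}
\E\|\Pi g_T\|^2=\sum_{0\le n<T}\E\|\Pi\Lc^{0,n}_\kappa b\|^2 .
\end{equation}

\subsection{Convexity along rays}

We use the two-sided Oseledets theorem \cite[Chapters 3 and 4]{Arn}. At almost every $(\omega,x)$ there is a splitting $\R^d=\bigoplus_\lambda E_\lambda$, indexed by the exponents, with two properties. First, $\frac1n\log|A_n\xi|\to\lambda$ as $n\to\pm\infty$, uniformly over unit vectors $\xi\in E_\lambda$. Second, the projections associated with $\bigoplus A_nE_\lambda$ have norm $e^{o(|n|)}$. We call such points \emph{regular}. For $\xi=\sum\xi^\lambda\ne0$ put
\[
h_\xi(t)=\max_\lambda\big(\log|\xi^\lambda|+\lambda t\big).
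\]
This function is convex and piecewise linear, its slopes are exponents, and
\begin{equation}\label{eq:osel}
\sup_{\xi\ne0}\big|\log|A_n\xi|-h_\xi(n)\big|=o(|n|).
\end{equation}
We call $\omega$ \emph{typical} if \eqref{eq:birk} holds and almost every $x$ is regular.

\subsection{Fourier mass in phase space}

Give $Z=\T^d\times(\R^d\setminus\{0\})$ the metric $|dx|^2+|d\xi|^2/|\xi|^2$. Write $\|a\|_{\Lip}=\sup|a|+\Lip(a)$ and $r(x,\xi)=\log|\xi|$. A diffeomorphism $F$ acts on $Z$ by
\[
\Phi_F(x,\xi)=\big(F(x),(D_xF)^{-T}\xi\big).
\]
This map is $CK(F)^3$-Lipschitz, and $|r\circ\Phi_F-r|\le\log K(F)$. Set
\[
\Phi_{n,k}=\Phi_{f^{n,k}},\qquad r_{n,k}=r\circ\Phi_{n,k},\qquad v_{n,k}=\frac{r_{n,k}-r}{k-n}.
\]
So $v_{n,k}(z)$ is the mean speed, between times $n$ and $k$, of the ray which passes through $z$ at time $n$.

\begin{proposition}\label{prop:mu}
There are $C>0$ and $\vartheta\in(0,1)$, depending only on $d$, and finite measures $\mu_\phi$ on $Z$, $\phi\in L^2$, with the following properties.
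\begin{itemize}
\item[(i)] For Borel $0\le a\le1$, the map $\phi\mapsto(\int a\,d\mu_\phi)^{1/2}$ is a seminorm bounded by $C\|\phi\|$.
\item[(ii)] If $\phi$ vanishes off $Y$, then $\dist(x,Y)\le2|\xi|^{-1/2}$ for $\mu_\phi$-almost every $(x,\xi)$.
\item[(iii)] If $\alpha(x)$ and $a(\xi)$ are real and Lipschitz, and $a$ is supported in $\{r\ge t\}$ with $t\ge0$, then
\[
\Big|\int\alpha a\,d\mu_\phi-\int\alpha\phi\,\overline{a(D)\phi}\,dx\Big|\le C\|\alpha\|_{\Lip}\|a\|_{\Lip}\,e^{-\vartheta t}\|\phi\|^2 ,
\]
where $a(D)$ is the Fourier multiplier $a(k)$.
\item[(iv)] If $a(x,\xi)$ is Lipschitz and supported in $\{r\ge t\}$, and $F$ is a volume-preserving $C^2$ diffeomorphism, then
\[
\Big|\int a\,d\mu_{\Lc_F\phi}-\int a\circ\Phi_F\,d\mu_\phi\Big|\le CK(F)^C\|a\|_{\Lip}\,e^{-\vartheta t}\|\phi\|^2 .
\]
\end{itemize}
\end{proposition}

The proof is in Appendix \ref{app}. By (iii), up to errors $Ce^{-\vartheta t}\|\phi\|^2$,
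\begin{equation}\label{eq:tail}
\|\Pi_{\ge e^{t+1}}\phi\|^2\le\int\chi(r-t)\,d\mu_\phi\le\|\Pi_{>e^t}\phi\|^2 .
\end{equation}

\section{Cascade speeds}\label{sec:speed}

Fix a typical $\omega$. For $s\ge0$ define the space of \emph{slow} scalars
\[
\Sc_s=\{\phi\in L^2:\ \|\Pi_{>e^{s'n}}\phi_n\|\to0\text{ for every }s'>s\},
\]
and let $Q_s$ be the orthogonal projection onto it. These spaces are closed, increasing and right-continuous in $s$. Since $\|\phi_n\|_{H^1}\le K_{0,n}\|\phi\|_{H^1}$, we have $\Sc_\Lambda=L^2$. Hence $\V=\int s\,dQ_s$ is self-adjoint and $0\le\V\le\Lambda$.

Equivalently, $\phi\in\Sc_s$ if and only if, for every $s'>s$, the $L^2$ distance from $\phi_n$ to the $H^1$ ball of radius $e^{s'n}$ tends to zero. So $\Sc_s$ contains the constants and is stable under conjugation and under $\phi\mapsto|\phi|$. It is therefore the $L^2$ space of a $\sigma$-algebra, and $Q_s$ is a conditional expectation.

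The content of Theorem \ref{thm:speed} is that a scalar orthogonal to $\Sc_s$ is entirely fast.

\subsection{Propagation estimates}

Let $0<s\le s'$, $\delta>0$ and $n_0\ge1$. Let $c\in(0,\frac15)$ be a small constant, fixed below in terms of $s,d,\Lambda$, and write $n^+=\lceil(1+c)n\rceil$. Let $Y$ be the set of regular $x$ such that
\begin{itemize}
\item no exponent at $x$ lies in $(s-2\delta,s'+6\delta)$, and
\item the left side of \eqref{eq:osel} is at most $c\delta n/5$ for all $n\ge n_0$.
\end{itemize}
The cutoff $\tau_n=\chi\big((v_{n,n^+}-s')/\delta-3\big)$ vanishes where $v_{n,n^+}\le s'+3\delta$ and equals $1$ where $v_{n,n^+}\ge s'+4\delta$. Given $\psi\in L^2$, define its \emph{outgoing} and \emph{incoming} masses above level $t$ by
\[
O_n(t)=\int\chi(r-t)\,\tau_n\,d\mu_{\psi_n},\qquad I_n(t)=\int\chi(r-t)(1-\tau_n)\,d\mu_{\psi_n}.
\]

\begin{lemma}\label{lem:prop}
Let $\varepsilon_m=\sum_{j\ge m}e^{-\vartheta sj/2}$. For all large $m$, all $n\ge m^+$, and all $\psi$ vanishing off $Y$,
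\begin{align}
O_m(sm)&\le O_n\big(sm+(s'+\delta)(n-m)\big)+\varepsilon_m\|\psi\|^2,\label{eq:out}\\
I_n(sn)&\le I_m\big(sm+\delta(n-m)\big)+\varepsilon_m\|\psi\|^2.\label{eq:in}
\end{align}
\end{lemma}

\begin{proof}
Call $(j,j')$ a step if $j^+\le j'\le(1+3c)j$. For large $m$, every $n\ge m^+$ is reached from $m$ by finitely many steps. It is therefore enough to prove, for each step with $j$ large,
\begin{align}
O_j(t)&\le O_{j'}\big(t+(s'+\delta)(j'-j)\big)+e^{-\vartheta sj/2}\|\psi\|^2&&(t\ge sj),\label{eq:out1}\\
I_{j'}(t)&\le I_j\big(t-(s-\delta)(j'-j)\big)+e^{-\vartheta sj/2}\|\psi\|^2&&(t\ge sj').\label{eq:in1}
\end{align}

Only times in $J=[j,(1+5c)j]$ are involved. By \eqref{eq:birk}, for large $j$, the number $K(f^{j,j'})$ and the Lipschitz constants of $\tau_j$, $\tau_{j'}$ and $r_{j,k}$, $k\in J$, are at most $e^{Cc\Lambda j}$. Fix $c$ so small that these quantities, and the prefactor in Proposition \ref{prop:mu}(iv), are at most $e^{\vartheta sj/4}$. By that proposition we need only compare the integrands at $z$ and at $z'=\Phi_{j,j'}z$, for $\mu_{\psi_j}$-almost every $z$. If $r(z)<sj/2$, the integrands on the left of \eqref{eq:out1} and \eqref{eq:in1} vanish. So assume $r(z)\ge sj/2$.

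The function $\psi_j$ vanishes off $f^j(Y)$. By Proposition \ref{prop:mu}(ii), $z$ lies within $Ce^{-sj/4}$ of a point $(f^jx,A_j(x)\xi)$ with $x\in Y$. Writing $h=h_\xi$, we get
\[
|r_{j,k}(z)-h(k)|\le\tfrac25c\delta j+1,\qquad k\in J .
\]
So on each subinterval of $J$ of length at least $cj$, the mean slopes of $k\mapsto r_{j,k}(z)$ and of $h$ differ by at most $\delta$.

Suppose $\tau_j(z)>0$. Then the mean slope of $h$ on $[j,j^+]$ exceeds $s'+2\delta$. By convexity the same holds on $[j,j']$. By convexity and the gap in the exponents, $h'\ge s'+6\delta$ after time $j^+$. Hence $v_{j,j'}(z)\ge s'+\delta$ and $\tau_{j'}(z')=1$. This proves \eqref{eq:out1}.

Suppose $\tau_{j'}(z')<1$. Then the mean slope of $h$ on $[j',j'^+]$ is less than $s'+5\delta$. By convexity and the gap, $h'\le s-2\delta$ before time $j'$. Hence $v_{j,j'}(z)\le s-\delta$ and $\tau_j(z)=0$. This proves \eqref{eq:in1}.
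\end{proof}

Let $X_{s,s'}$ be the set of regular $x$ having no exponent in $[s,s']$. By \eqref{eq:osel}, $|X_{s,s'}\setminus Y|$ is as small as we like if $\delta$ is small and then $n_0$ is large.

\begin{proposition}\label{prop:key}
Let $\phi^{(i)}$ be bounded in $L^\infty$, vanish off $X_{s,s'}$, and converge weakly in $L^2$ to $\phi$. Suppose that $\|\Pi_{>e^{s'n_i}}\phi^{(i)}_{n_i}\|\to0$ for some times $n_i\to\infty$. Then $\phi\in\Sc_s$.
\end{proposition}

\begin{proof}
Given $\eta>0$, choose $Y$ so that $\|1_{Y^c}\phi^{(i)}\|\le\eta$ for all $i$. Then also $\|1_{Y^c}\phi\|\le\eta$.

Fix a large $m$, and apply \eqref{eq:out} to $\psi=1_Y\phi^{(i)}$ with $n=n_i$. For large $i$ the level on the right exceeds $s'n_i$. By \eqref{eq:tail}, the limit superior of $O_m(sm)$ as $i\to\infty$ is at most $\eta^2+C\varepsilon_m$. By Proposition \ref{prop:mu}(i), $O_m(sm)$ is a weakly lower semicontinuous function of $\psi$. So $O_m(sm)\le\eta^2+C\varepsilon_m$ for $\psi=1_Y\phi$.

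Now apply \eqref{eq:in} to $\psi=1_Y\phi$. Since $\mu_{\psi_m}$ is finite, letting $n\to\infty$ and then $m\to\infty$ gives $I_n(sn)\to0$. Adding the two bounds and using \eqref{eq:tail}, we find
\[
\limsup_n\|\Pi_{\ge e^{sn+1}}\phi_n\|\le2\eta .
\]
As $\eta$ is arbitrary, $\phi\in\Sc_s$.
\end{proof}

Taking a constant sequence gives the following special case:
\begin{equation}\label{eq:gap}
\text{if $s''<s'$ and $\phi\in\Sc_{s''}\cap L^\infty$ vanishes off $X_{s,s'}$, then $\phi\in\Sc_s$.}
\end{equation}

\subsection{Proof of Theorem \ref{thm:speed}}

Call $s>0$ \emph{good} if $|X_{s,s}|=1$. All but countably many $s$ are good, since each point has at most $d$ exponents. For good $s$ put $R_n\phi=(P_{e^{sn}}\phi_n)\circ f^n$. If $\phi$ is bounded, Proposition \ref{prop:key} shows that every weak limit point of $R_n\phi$ lies in $\Sc_s$. Thus $(1-Q_s)R_n\phi\rightharpoonup0$, and by density this holds for all $\phi\in L^2$. If $\phi\perp\Sc_s$, it follows that
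\[
\|\Pi_{\le e^{sn}/2}\,\phi_n\|^2\le\langle R_n\phi,\phi\rangle=\langle(1-Q_s)R_n\phi,\phi\rangle\to0 .
\]

Now let $s_1<s<s_2$, with $s_2$ good and $s$ arbitrary. The projection $\Pi_{\le e^{sn}}$ asymptotically fixes $(Q_{s_1}\phi)_n$ and annihilates $((1-Q_{s_2})\phi)_n$. At a continuity point $s$, the remainder $(Q_{s_2}-Q_{s_1})\phi$ is as small as we like. This proves \eqref{eq:speed}. It also shows that $Q_s$ depends measurably on $\omega$.

\medskip
\noindent\emph{Part (a).} Bounded functions are dense in each $\Sc_{s''}$. So by \eqref{eq:gap}, $\V$ has no spectrum in $(s,s')$ whenever $|X_{s,s'}|=1$. This gives the first assertion, and also $\|\V\|\le\operatorname{ess\,sup}\lambda_1$.

Conversely, let $s$ be good and less than $\operatorname{ess\,sup}\lambda_1$. Take $s'=s$, and choose $Y$ so that $Y\cap\{\lambda_1>s\}$ has positive volume. Fix $m$ large, with $\varepsilon_m<\frac14$. For $x$ in this set, the matrix $(Df^{m,m^+})^{-T}$ at $f^mx$ has norm at least $e^{(s+5\delta)(m^+-m)}$. Hence there are a coordinate vector $e$ and a subset $Y'$ of positive volume with $\tau_m(f^mx,e)=1$ for $x\in Y'$.

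Define $\psi$ by $\psi_m=|Y'|^{-1/2}1_{f^m(Y')}\,e_{qe}$, where $q$ is a large integer. As $q\to\infty$, Proposition \ref{prop:mu}(ii) and (iii) show that $\mu_{\psi_m}$ puts mass $1-o(1)$ on points with $\dist(x,f^m(Y'))=o(1)$ and $|\xi-qe|=o(q)$. Since $\tau_m$ is Lipschitz and homogeneous of degree zero in $\xi$, we have $O_m(sm)>\frac34$ for large $q$. Then \eqref{eq:out} and \eqref{eq:tail} give $\liminf_n\|\Pi_{>e^{sn}}\psi_n\|^2\ge\frac12$. Therefore $\|\V\|\ge s$.

\medskip
\noindent\emph{Part (b).} By truncation we may take $\phi\in\Sc_s$ bounded. For $s'>s$, the functions $(P_{e^{s'n}}\phi_n)\circ f^n$ converge to $\phi$ in $L^2$, hence almost everywhere along a subsequence. Their values at $x$ and $y$ differ by at most $C\|\phi\|_\infty e^{s'n}\dist(f^nx,f^ny)$. Intersecting the resulting sets of full volume over rational $s'>s$ completes the proof. \qed

\begin{example}[Area-preserving maps]\label{ex:surface}
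Let $f$ be any area-preserving $C^2$ diffeomorphism of $\T^2$. By Pesin's theorem \cite{Pes}, the set $\{\lambda_1>0\}$ is, up to a null set, a countable union of sets $B_j$ of positive area. These are permuted by $f$ in finite cycles, with Bernoulli return maps. Functions constant along stable manifolds are measurable for the Pinsker algebra \cite[Theorem B]{LY}, so they are constant on each $B_j$.

Each $1_{B_j}$ is periodic, hence lies in $\Sc_0$ and commutes with every $Q_s$. By \eqref{eq:gap} and Theorem \ref{thm:speed}(b), $\V b=0$ on $\{\lambda_1=0\}$, and $\V b=\lambda_1(B_j)(b-\bar b_j)$ on $B_j$, where $\bar b_j$ is the mean of $b$ on $B_j$. Thus Theorem \ref{thm:transient} holds with
\[
\beta(\sigma)=\sum_{j:\ \lambda_1(B_j)>\sigma}\frac1{\lambda_1(B_j)}\int_{B_j}|b-\bar b_j|^2 .
\]
This allows for elliptic islands and for arbitrarily slow mixing in the chaotic region.
\end{example}

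\section{Batchelor's law}\label{sec:law}

\subsection{Effect of diffusivity}

\begin{lemma}\label{lem:compare}
For $m<n$ and $R\ge1$,
\begin{align}
\|(\Lc^{m,n}_\kappa-\Lc^{m,n})\phi\|&\le C\sqrt\kappa\,K_{m,n}^C\,R\,\|\phi\|+2\|\Pi_{>R}\Lc^{m,n}\phi\|,\label{eq:A}\\
\|P_R\Lc^{m,n}_\kappa\phi\|&\le\|P_R\Lc^{m,n}\phi\|+C\sqrt\kappa\,K_{m,n}^C\|\phi\|,\label{eq:B}\\
\|\Lc^{m,n}_\kappa\phi\|_{H^1}&\le CK(f_n)\,\kappa^{-1/2}\|\phi\|.\label{eq:C}
\end{align}
\end{lemma}

\begin{proof}
The last bound is the smoothing property of $e^{\kappa\Delta}$. This operator is also an average of translations by Gaussian vectors of size $\sqrt\kappa$. Insert such a translation after each map in $f^{m,n}$, call the result $\tilde F$, and put $H=\tilde F\circ f^{n,m}$. Then $\Lc^{m,n}_\kappa=\tilde\E[\Lc_H]\Lc^{m,n}$, where $\tilde\E$ averages over the translations. By the chain rule, $\epsilon:=\|H-\mathrm{id}\|_{C^1}$ satisfies $\tilde\E\epsilon\le C\sqrt\kappa K_{m,n}^C$.

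It suffices to show that
\[
\|(\Lc_H-1)\Pi_{\le R}\|\le C\epsilon R,\qquad\|\Lc_H^{-1}P_R\Lc_H-P_R\|\le C\epsilon .
\]
Both bounds are trivial if $\epsilon>\frac12$. Otherwise the first follows by integrating the gradient along the straight homotopy from the identity to $H$. For the second, lift to $\R^d$. The two operators have kernels $R^d\check p(R(Hx-Hy))$ and $R^d\check p(R(x-y))$, and $|Hx-Hy-(x-y)|\le\epsilon|x-y|$. Now apply Schur's test.
\end{proof}

\begin{proposition}\label{prop:kappa}
Let $\omega$ be typical, and let $n\to\infty$ with $|\log\kappa|/(2n)\to s\in(0,\infty]$. If $s$ is a continuity point of $s\mapsto Q_s\phi$, or if $s=\infty$ and $Q_\infty:=1$, then $\|\Lc^{0,n}_\kappa\phi-(Q_s\phi)_n\|\to0$.
\end{proposition}

\begin{proof}
All the operators are contractions, so by approximation it suffices to treat two cases.

First let $\phi\in\Sc_{s_1}$ with $s_1<s_2<s$. Cut $[0,n]$ into a fixed number $q$ of nearly equal windows, and take $R=e^{s_2n}$. If $q$ is large, \eqref{eq:birk} gives $\sqrt\kappa K_{m,m'}^CR\to0$ on each window $[m,m']$. Also $\|\Pi_{>R}\phi_{m'}\|\to0$. Applying \eqref{eq:A} to $\phi_m$ on each window and telescoping gives $\|\Lc^{0,n}_\kappa\phi-\phi_n\|\to0$.

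Next let $\phi=(Q_{(1+\epsilon)\lambda}-Q_\lambda)\phi$, where $(1+2\epsilon)s<\lambda$ and $\epsilon$ is small in terms of $s,d,\Lambda$. Put $W=\frac12|\log\kappa|$ and
\[
m=\lfloor(1-\epsilon)W/\lambda\rfloor,\qquad m'=\lceil(1+2\epsilon)W/\lambda\rceil,\qquad R=e^{(1+\epsilon)W}.
\]
Eventually $m'\le n$. By the first case, $\|\Lc^{0,m}_\kappa\phi-\phi_m\|\to0$. By \eqref{eq:speed}, $\|P_R\phi_{m'}\|\to0$. Since $\epsilon$ is small, $\sqrt\kappa K_{m,m'}^C\to0$, so \eqref{eq:B} gives $\|P_R\Lc^{0,m'}_\kappa\phi\|\to0$. By \eqref{eq:C}, $\|(1-P_R)\Lc^{0,m'}_\kappa\phi\|\to0$ as well. Hence $\|\Lc^{0,n}_\kappa\phi\|\to0$.
\end{proof}

In the limit of Theorem \ref{thm:transient}, this gives
\begin{equation}\label{eq:nokappa}
\frac1T\sum_{n<T}\E\|\Pi_{\le N}(\Lc^{0,n}_\kappa b-b_n)\|\to0 .
\end{equation}
Indeed, pass to a subsequence on which $|\log\kappa|/(2T)\to a'\in[a,\infty]$, and take $n=\lfloor tT\rfloor$ with $t\in(0,1)$. For almost every $(t,\omega)$, Proposition \ref{prop:kappa} applies with $s=a'/t$. Since $\frac1n\log N\to a/t\le s$, we also have $\|\Pi_{\le N}((1-Q_s)b)_n\|\to0$. Dominated convergence gives \eqref{eq:nokappa}.

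By \eqref{eq:ito} and \eqref{eq:nokappa}, the expected spectra of $g_T$ with and without diffusion differ by $o(T)$ in $\ell^1(\{|k|\le N\})$. So it suffices to prove Theorem \ref{thm:transient} for $\kappa=0$. In that case, Theorem \ref{thm:speed} gives
\[
\frac1T\sum_{n<T}\E\|\Pi_{\le N}b_n\|^2\to\int_0^1\varrho([0,a/t])\,dt=\int\min\{1,a/\lambda\}\,d\varrho(\lambda),
\]
which is \eqref{eq:cumT}.

\subsection{Speeds over bounded times}

To resolve individual shells, we need the mass to travel at its asymptotic speed over windows of bounded length. Write $\mu_n=\mu_{b_n}$.

\begin{lemma}\label{lem:local}
Let $a>0$. There is $c>0$ such that, with $M=\lceil cn\rceil$ and for every $\eta>0$,
\begin{gather}
\mu_n\{r\ge an,\ |v_{n,n\pm M}-r/n|>\eta\}\to0\quad\text{almost surely},\label{eq:macro}\\
\lim_{m\to\infty}\limsup_{n\to\infty}\E\,\mu_n\{r\ge an,\ |v_{n,n+m}-r/n|>\eta\}=0.\label{eq:micro}
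\end{gather}
\end{lemma}

\begin{proof}
Take $c$ so small that the powers of $K_{n-M,n+M}$ arising below are eventually at most $e^{\vartheta an/20}$.

Let $\epsilon<a/4$ and $s_j=a/2+j\epsilon$. Write $b$ as the sum of $Q_{a/2}b$ and finitely many pieces $\psi=(Q_{s_{j+1}}-Q_{s_j})b$. By Proposition \ref{prop:mu}(i), it suffices to treat each piece separately. By \eqref{eq:tail}, $Q_{a/2}b$ has vanishing mass in $\{r\ge an\}$.

For the piece $\psi$, let $\alpha:\R\to[0,1]$ be Lipschitz, equal to $1$ on $[s_j,s_{j+1}]$, and zero outside $[s_j-\epsilon,s_{j+1}+\epsilon]$. For $k\in\{n-M,n,n+M\}$, Theorem \ref{thm:speed} and Proposition \ref{prop:mu}(iii), (iv) give
\[
\int\alpha(r_{n,k}/k)\,d\mu_{\psi_n}\to\|\psi\|^2 .
\]
The integrand is at most $\chi(r-an/8)$, whose integral is at most $\|\psi\|^2+o(1)$. So outside a subset of $\{r\ge an\}$ of vanishing mass, $r_{n,k}=k(s_j+O(\epsilon))$ for all three values of $k$. At such points $v_{n,n\pm M}=r/n+O(\epsilon/c)$. Taking $\epsilon$ small proves \eqref{eq:macro}.

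For \eqref{eq:micro}, let $Y_n$ be the set of $y$ such that $(\theta^n\omega,y)$ is regular and
\[
\Big|v_{n,n+k}(y,\xi)-\frac{h_\xi(k)-h_\xi(0)}k\Big|\le\frac\eta{10}\qquad\text{for all }\xi\ne0,\ |k|\ge m ,
\]
where $h_\xi$ is formed at $(\theta^n\omega,y)$. By stationarity and \eqref{eq:osel}, $\E|Y_n^c|$ is independent of $n$ and tends to zero as $m\to\infty$. Over $Y_n$, convexity of $h_\xi$ gives, once $M\ge m$,
\[
v_{n,n-M}-\eta/5\le v_{n,n+m}\le v_{n,n+M}+\eta/5 .
\]
By Proposition \ref{prop:mu}(ii) and the Lipschitz bounds, for large $n$ the same inequalities hold with $\eta/2$ at $\mu_{1_{Y_n}b_n}$-almost every point of $\{r\ge an\}$. Let $B$ be the set in \eqref{eq:micro}, and $B'$ the union of the two sets in \eqref{eq:macro} with $\eta/2$ in place of $\eta$. Using Proposition \ref{prop:mu}(i) twice,
\[
\mu_n(B)^{1/2}\le\mu_n(B')^{1/2}+C\|b\|_\infty|Y_n^c|^{1/2}
\]
for large $n$. Square, and let $n\to\infty$ under the expectation and then $m\to\infty$.
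\end{proof}

\subsection{Proof of the shell law \eqref{eq:shellT}}

Define measures $G$ and $\bar G$ on $[0,\infty)$ by
\[
\int\zeta\,dG=\sum_{n<T}\sum_{k\ne0}\zeta(\log|k|)\,\E|\widehat{b_n}(k)|^2,\qquad d\bar G(t)=\beta(t/T)\,dt .
\]

\begin{proposition}\label{prop:test}
For each $a_0>0$,
\[
\lim_{\epsilon\to0}\limsup_{T\to\infty}\frac1T\sup_\zeta\Big|\int\zeta\,d(G-\bar G)\Big|=0,
\]
where $\zeta$ ranges over real functions vanishing on $(-\infty,a_0T]$ with $|\zeta|\le1$ and $\Lip(\zeta)\le\epsilon$.
\end{proposition}

\begin{proof}
All estimates will be uniform in $\zeta$, and constants may depend on $a_0$. Put
\[
Z(r)=\int_0^r\zeta,\qquad\Psi_t(r)=\frac{tZ(r)}r,\qquad y_n=\sum_{k\ne0}\Psi_n(\log|k|)\,\E|\widehat{b_n}(k)|^2 ,
\]
with $\Psi_t(r)=0$ for $r\le a_0T$. For $t\le2T$ we have $\|\Psi_t\|_{\Lip}\le CT$.

Fix $m$. For $n<T$ write $v=v_{n,n+m}$ and $\bar v=\frac1m\log K_{n,n+m}$, so that $|v|\le\bar v$. The variables $\bar v$ are uniformly integrable over all $n$ and $m$. By Proposition \ref{prop:mu}(iii) and (iv),
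\begin{equation}\label{eq:flux}
y_{n+m}-y_n=\E\int\big[\Psi_{n+m}(r+mv)-\Psi_n(r)\big]\,d\mu_n+o(1)
\end{equation}
uniformly in $n<T$. Indeed, the error is at most $CT\,\E\min\{1,K_{0,m}^Ce^{-\vartheta a_0T}\}$, which tends to zero because $\log K_{0,m}$ is integrable.

With $r_t=r+tv$, a direct computation gives
\[
\frac d{dt}\Psi_{n+t}(r_t)=\zeta(r_t)+1_{\{r_t>a_0T\}}\frac{nv-r}{r_t}\Big(\zeta(r_t)-\frac{Z(r_t)}{r_t}\Big).
\]
Let $D$ be the absolute difference between $\zeta(r)$ and $\frac1m$ times the bracket in \eqref{eq:flux}. Then:
\begin{itemize}
\item $D\le C(1+\bar v)$ everywhere;
\item $D\le\epsilon m\bar v+C\eta$ where $|v-r/n|\le\eta$;
\item $D=0$ where $r<a_0T/2$ and $m\bar v\le a_0T/2$.
\end{itemize}
Apply \eqref{eq:micro} with $a=a_0/2$, use uniform integrability, and sum over $n<T$. This yields
\[
\limsup_{T\to\infty}\frac1T\sup_\zeta\Big|\int\zeta\,dG-\frac1m\sum_{n<T}(y_{n+m}-y_n)\Big|\le C(\epsilon m+\eta)+\delta_{m,\eta},
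\]
where $\delta_{m,\eta}\to0$ as $m\to\infty$. The right side is small if we choose $\eta$, then $m$, then $\epsilon$.

The sum telescopes to $\frac1m\sum_{T\le n<T+m}y_n+O(m)$. For such $n$, the function $\lambda\mapsto Z(n\lambda)/(n\lambda)$ is bounded by $1$ and is $C$-Lipschitz. It differs from $Z(T\lambda)/(T\lambda)$ by $O(m/T)$. The weak convergence in Theorem \ref{thm:speed} is uniform over such test functions, so
\[
y_n=\int\frac{Z(T\lambda)}\lambda\,d\varrho(\lambda)+o(T)=\int\zeta\,d\bar G+o(T).\qedhere
\]
\end{proof}

Now put $w=\log L$ and $J_\ell=[\ell w,(\ell+1)w)$. Let $\zeta_0$ equal the sign of $(G-\bar G)(J_\ell)$ on each interval $J_\ell$ occurring in \eqref{eq:shellT}, and zero elsewhere. Let $\zeta_1$ be its moving average over windows of length $\sqrt w$. Let $\zeta_2$ be a $w^{-1/2}$-Lipschitz function with values in $[0,1]$, equal to $1$ within $\sqrt w$ of the endpoints of these intervals and zero beyond distance $2\sqrt w$. Then $|\zeta_0-\zeta_1|\le2\zeta_2$, and so
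\[
\sum_\ell|(G-\bar G)(J_\ell)|\le\Big|\int\zeta_1\,d(G-\bar G)\Big|+2\Big|\int\zeta_2\,d(G-\bar G)\Big|+4\int\zeta_2\,d\bar G .
\]
Proposition \ref{prop:test}, with $a_0/2$ in place of $a_0$, controls the first two terms as $w\to\infty$. The last term is $O(T/\sqrt w)$, since $\beta(\sigma)\le1/\sigma$. Finally, $\beta$ is monotone, so $\sum_\ell|\bar G(J_\ell)-\beta(\ell w/T)w|\le w/a_0=o(T)$. This proves \eqref{eq:shellT} and completes the proof of Theorem \ref{thm:transient}. \qed

\subsection{Proof of Theorem \ref{thm:stationary}}

By \eqref{eq:M}, $\E\|\Pi_{\le e^{sn}}b_n\|^2\to0$ for $s<\gamma$. So $\varrho$ is supported in $[\gamma,\Lambda]$, and $\beta=C_B$ on $[0,\gamma)$. Take $a=\gamma/2$ and $T=\lceil a^{-1}\log N\rceil$. By \eqref{eq:ito} and \eqref{eq:M}, the expected spectra of $g$ and $g_T$ differ in $\ell^1(\{|k|\le N\})$ by at most $CN^2e^{-2\gamma T}\to0$. Hence \eqref{eq:cumT} gives (i). By \eqref{eq:cumT} again, the shells with $L^\ell<e^{a_0T}$ contribute at most $2a_0C_BT+o(T)$ to the sum in (ii). So \eqref{eq:shellT} gives (ii) on letting $a_0\to0$.

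In (iii), the only positive exponent is $\lambda=\lambda_1$. Therefore $\V b=\lambda b$ and $C_B=1/\lambda$. By \eqref{eq:nokappa} we may set $\kappa=0$. By \eqref{eq:speed}, the packets $b_n$ that lie below $N$ are asymptotically those with $n<\lambda^{-1}\log N$. By the ergodic theorem for $\Theta$, it is then enough to show, for Lipschitz $\alpha$, that
\begin{equation}\label{eq:ang}
\E\sum_{k\ne0}\alpha(k)|\widehat{b_n}(k)|^2-\E\int\alpha(E^+\circ\Theta^n)\,|b|^2\,dx\to0 .
\end{equation}

Given $\epsilon>0$, mollify $\alpha(E^+)$ in $x$ to get a bounded $\tilde\alpha(\omega,x)$, Lipschitz in $x$ uniformly in $\omega$, with $|\tilde\alpha-\alpha(E^+)|\le\epsilon$ off a set of measure $\epsilon$. Take $M$ from Lemma \ref{lem:local} with $a=\lambda/2$. Let $Y_n$ be the set of $y$ such that this inequality holds at $(\theta^n\omega,y)$ and $v_{n,n-M}(y,\cdot)\ge\lambda/4$ on $E^+$. Then $\E|Y_n^c|\le2\epsilon$ for large $n$.

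We use \eqref{eq:macro} and Proposition \ref{prop:mu}(i), (ii) as in the proof of Lemma \ref{lem:local}. Outside a set of expected $\mu_n$-mass $O(\epsilon)+o(1)$, each $(x,\xi)$ with $r\ge\lambda n/2$ has $x$ exponentially close to some $y\in Y_n$ with $v_{n,n-M}(y,\xi)\ge\lambda/4$. One matrix of determinant $\pm1$ then contracts both $\xi$ and $E^+(\theta^n\omega,y)$ by a factor $e^{-\lambda M/4}$. So the sine of their angle is at most $e^{-\lambda M/2}$, and $|\alpha(\xi)-\tilde\alpha(\theta^n\omega,x)|\le2\epsilon$ for large $n$. Consequently
\[
\E\int\chi(r-\lambda n/2)\big(\alpha(\xi)-\tilde\alpha(\theta^n\omega,x)\big)\,d\mu_n=O(\epsilon)+o(1).
\]
By Proposition \ref{prop:mu}(iii) and \eqref{eq:speed}, this expression differs from the left side of \eqref{eq:ang} by $O(\epsilon)+o(1)$. This proves (iii). \qed

\begin{remark}\label{rmk:erg}
If \eqref{eq:M} holds for every smooth mean-zero source, then $\Theta$ is ergodic. Indeed, let $\psi(\omega,x)$ be bounded and invariant with zero spatial mean. For smooth mean-zero $b$, $\langle\psi(\omega),b\rangle=\langle\psi(\theta^n\omega),b_n\rangle\to0$ in probability. So $\psi=0$, and invariant functions depend on $\omega$ alone.
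\end{remark}

\subsection{Continuous time}\label{sec:cont}

Let $u$ be a stationary divergence-free field with $\E\|u(0,\cdot)\|_{C^2}<\infty$, whose time-one shift is ergodic. Let $S=b\dot W$, with $W$ an independent Brownian motion. Let $f_n$ be the flow map from time $n-1$ to time $n$, and let $\Lc^{s,t}_\kappa$ be the propagator of \eqref{eq:pde} without source. Replace $K(f_n)$ by its upper bound $\exp\big(C\int_{n-1}^n(1+\|u\|_{C^2})\,dt\big)$, and in \eqref{eq:M} allow real times. Then Theorems \ref{thm:speed}--\ref{thm:stationary} hold as stated. Two points need checking.

First, Lemma \ref{lem:compare} remains true. Take $\tilde F$ to be the flow of $dX=u\,dt+\sqrt{2\kappa}\,dB$ and use Gronwall's inequality. For \eqref{eq:C}, the energy identity provides a time in $[n-1,n]$ at which the $H^1$ norm is at most $C\kappa^{-1/2}\|\phi\|$. Afterwards this norm grows by a factor of at most $K(f_n)$.

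Second, for integer $T$ the It\^o isometry replaces \eqref{eq:ito} by
\[
\E\|\Pi g_T\|^2=\int_0^1\sum_{n<T}\E\|\Pi\Lc^{0,n}_\kappa\Lc^{-\tau,0}_\kappa b\|^2\,d\tau .
\]
As $\kappa\to0$, $\Lc^{-\tau,0}_\kappa b\to\Lc^{-\tau,0}b$ in $L^2(\Omega\times\T^d)$. The proofs above apply without change to a bounded source that depends on $\omega$. By the $H^1$ description of $\Sc_s$, the map $\Lc^{-\tau,0}$ carries the slow spaces at time $-\tau$ onto those at time $0$. So $\Lc^{-\tau,0}b$ has the same measure $\varrho$ as $b$, and we conclude by integrating in $\tau$.

For example, \eqref{eq:M} holds for all smooth mean-zero $b$ when $u$ is the stationary solution of the 2D stochastic Navier--Stokes equations considered in \cite{BBPS1,BBPS2}. For that flow Batchelor's constant is therefore exactly $1/\lambda_1$.

\section{Steady sources}\label{sec:steady}

Assume the hypotheses of Theorem \ref{thm:steady}. Since $|\E\langle b_n,b\rangle|\le Ce^{-\gamma n}$, we have $\E\|S_n\|^2=\sigma^2n+O(1)$. By stationarity, any $n$ consecutive terms of the series for $g$ have a sum of mean square norm $O(n)$. Put $\psi^M=S_M/\sqrt M$.

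\begin{claim}\label{cla:block}
Let $0<s_-<\lambda<s_+$. There is $j_0$ such that, for each fixed $j\ge j_0$,
\[
\lim_{M\to\infty}\E\big\|\big(\Pi_{\le e^{s_-jM}}+\Pi_{>e^{s_+jM}}\big)\psi^M_{jM}\big\|^2=0 .
\]
\end{claim}

\begin{proof}[Proof of Theorem \ref{thm:steady} assuming Claim \ref{cla:block}]
Take $s_\pm=\lambda\pm\eta$ and $M=\lceil\epsilon\log N\rceil$. Split the series for $g$ into blocks of $M$ terms. The $j$-th block has the law of $\sqrt M\,\psi^M_{jM}$.

By \eqref{eq:M}, the blocks with $j\epsilon\ge2/\gamma$ contribute $o(1)$ in total to $\Pi_{\le N}g$. Boundedly many blocks remain. Up to errors of mean square $o(\log N)$, the projection $\Pi_{\le N}$ fixes those with $j\ge j_0$ and $s_+j\epsilon<1$, and annihilates those with $j\ge j_0$ and $s_-j\epsilon>1$. The other blocks form two runs of consecutive terms, of total length $O((j_0\epsilon+\eta)\log N)$. Letting $N\to\infty$, then $\epsilon\to0$, then $\eta\to0$, we obtain
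\[
\E\|\Pi_{\le N}g-S_{\lfloor\lambda^{-1}\log N\rfloor}\|^2=o(\log N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim \ref{cla:block}]
Consider an interval $[s,s']$ that contains no exponent. Since the exponents are constant, we can fix $\delta$ so that the sets $Y$ of Lemma \ref{lem:prop} exhaust $\Omega\times\T^d$ as $n_0\to\infty$. By uniform integrability, $\E\|1_{Y^c}\psi^M\|^2$ is then small uniformly in $M$, and the event that $M$ is too small for the lemma contributes $o(1)$. The cutoffs $\tau_n$ do not depend on $n_0$. So \eqref{eq:out} and \eqref{eq:in} hold for $\psi^M$ itself, in expectation and with error $o(1)$, at times $m=iM$ and $n=jM$ with $j\ge2i$ fixed.

The bound $\|\psi^M_M\|_{H^1}\le\sqrt MK_{-M,M}\|b\|_{H^1}$ gives $\E I_M(3\Lambda M)\to0$. By \eqref{eq:in},
\begin{equation}\label{eq:noin}
\E I_{jM}(sjM)\to0\qquad\text{for }j\ge j_1:=2+\lceil3\Lambda/\delta\rceil .
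\end{equation}

First take $\lambda<s<s_+$ and $s'=s+\Lambda$. Then $\tau_n\equiv0$ for large $n$, because $v_{n,n^+}\le\Lambda+o(1)$. So \eqref{eq:noin} and \eqref{eq:tail} give the high-frequency half of the claim.

Next take $s_-<s'<\lambda$ and $0<s<\min\{\gamma,s'\}$. By \eqref{eq:M}, $\E\|\Pi_{\le e^{sj_1M+1}}\psi^M_{j_1M}\|^2\to0$. Together with \eqref{eq:noin}, this gives $\E O_{j_1M}(sj_1M)=\E\|\psi^M\|^2+o(1)$. By \eqref{eq:out} and \eqref{eq:tail}, for $j\ge2j_1$ all but $o(1)$ of the mass of $\psi^M_{jM}$ lies above $e^{s'(j-j_1)M}$. For large $j$ this exceeds $e^{s_-jM}$.
\end{proof}

\begin{example}[Pierrehumbert's flow]\label{ex:pierre}
Let each $f_n$ be a vertical sine shear followed by a horizontal one, of amplitude $A>0$ and with independent uniform phases. The exponential mixing theorem of \cite{BCG} gives \eqref{eq:M} for $\kappa=0$ and all smooth mean-zero $b$. So the exponents are constant by Remark \ref{rmk:erg}, and $\lambda_1>0$ by Theorem \ref{thm:speed}.

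The operator $\E\Lc_{f_1}$ is the Fourier multiplier $p_k=J_0(2\pi Ak^1)J_0(2\pi Ak^2)$, where $J_0$ is the Bessel function. Since $\sup_{k\ne0}|p_k|<1$, the tracer is a Markov chain with a spectral gap, and the central limit theorem holds for $S_n$. Thus, at every amplitude and for every smooth real mean-zero steady source,
\[
\lim_{N\to\infty}\frac{\E\|\Pi_{\le N}g\|^2}{\log N}=\frac1{\lambda_1}\sum_{k\ne0}\frac{1+p_k}{1-p_k}\,|\hat b(k)|^2>0 .
\]
\end{example}

\section{Exceptional shells}\label{sec:counter}

We prove Theorem \ref{thm:counter}. The idea is to let the fastest direction pause for long stretches, while a slower direction keeps mixing.

Identify the lattice of wavenumbers $\Z^3$ with the ring of integers of a totally real cubic field, with embeddings $\sigma_1,\sigma_2,\sigma_3$. Then $|k|\approx\max_i|\sigma_i(k)|$, and $\prod_i|\sigma_i(k)|\ge1$ for $k\ne0$. By Dirichlet's theorem there are two multiplicatively independent, totally positive units $u_1,u_2$. For $v\in\Z^2$ let $u^v=u_1^{v_1}u_2^{v_2}$, and let $T_v$ be the automorphism of $\T^3$ with $\Lc_{T_v}e_k=e_{u^vk}$.

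The linear forms $l_i(v)=\log\sigma_i(u^v)$ sum to zero, and $(l_1,l_2)$ extends to an isomorphism of $\R^2$. Choose $p,q\in\R^2$ with $(l_1,l_2)(p)=(0,1)$ and $(l_1,l_2)(q)=(4,0)$.

Let $(m_j)_{j\ge1}$ be integers, chosen below. Concatenate IID words of the form $0^{m_j}1^{m_j}0^{m_j}$, where type $j$ has probability proportional to $2^{-j}/m_j$. Let $(\epsilon_n)_{n\in\Z}$ be the stationary version of this binary sequence. It is ergodic, and a given site lies in a word of type $j$ with probability $2^{-j}$, at a uniform position.

Let $w_0$ be uniform in $[0,1)^2$, and put
\[
w_n-w_{n-1}=p+\epsilon_nq,\qquad f_n=T_{\lfloor w_n\rfloor-\lfloor w_{n-1}\rfloor}.
\]
The process $(\epsilon_n,w_n\bmod1)$ is stationary. We pass to an ergodic component, which does not change the law of $(\epsilon_n)$. The maps $f_n$ take finitely many values, and $f^{m,n}=T_v$ with $v=w_n-w_m+O(1)$.

For this $v$ we have $l_2(v)=n-m+O(1)$. Hence, for $k\ne0$,
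\[
|u^vk|\gtrsim e^{n-m}|\sigma_2(k)|\gtrsim e^{n-m}|k|^{-2}.
\]
Diffusion only damps each mode, so the mixing estimate follows.

For $b=e_{k_0}$, the packet $b_n$ is a single mode $k_n$, with
\[
\log|k_n|=\max\{4(\epsilon_1+\dots+\epsilon_n),\,n\}+O(1).
\]
With probability $2^{-j}/3$, site $1$ lies in the first block of zeros of a word of type $j$. In that case $\log|k_n|=4m_j+O(1)$ for all $m_j$ times $n$ in the last block of that word. By \eqref{eq:ito}, for a constant $C$ independent of $j$,
\[
\lim_{\kappa\to0}\E\|\Pi_{[e^{4m_j-C},\,e^{4m_j+C})}g\|^2\ge2^{-j}m_j/3 .
\]
Since $F(N)=o(\log N)$, we can choose $m_j\ge j$ so that $2^{-j}m_j\ge jF(N)$ whenever $|\log N-4m_j|\le j$. For fixed $L$, the band above is covered by a bounded number of shells $[L^\ell,L^{\ell+1})$. One of them carries a fixed fraction of this mass, which proves the theorem. \qed

\appendix
\section{Proof of Proposition \ref{prop:mu}}\label{app}

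\subsection{Construction}

Fix a smooth $\varphi\ge0$, supported in $(-1,1)$, with $\sum_{j\in\Z}\varphi(t-j)=1$. Put $\varphi_j(\xi)=\varphi(\log|\xi|-j)$. Fix a smooth real $w$ supported in the unit ball of $\R^d$, with $\int w^2=1$, and put $w_j(y)=e^{jd/4}w(e^{j/2}y)$. Define $\mu_\phi=\sum_{j\ge0}\varphi_j\,\mu^j_\phi$, where
\[
d\mu^j_\phi=\Big|\int_{\R^d}\phi(x+y)w_j(y)e^{-2\pi i\xi\cdot y}\,dy\Big|^2dx\,d\xi .
\]
Property (ii) and the seminorm property in (i) are immediate. From now on $\|\phi\|=1$.

For symbols $a(x,\xi)$ that are Lipschitz in $x$ and smooth in $\xi$, let
\[
\|a\|_*=\max_{|\nu|\le1,\ |\nu|+|\nu'|\le d+4}\ \sup|\xi|^{|\nu'|}\,|\partial_x^\nu\partial_\xi^{\nu'}a| .
\]
The chain rule gives $\|a\circ\Phi_F\|_*\le CK(F)^C\|a\|_*$. For compactly supported $a$, put
\[
\check a(x,z)=\int a(x,\xi)e^{2\pi i\xi\cdot z}\,d\xi,\qquad W_\phi(a)=\int_{\T^d}\int_{\R^d}\check a(x,z)\,\phi(x)\overline{\phi(x+z)}\,dz\,dx .
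\]
If $\check a$ is replaced by any kernel $k(x,z)$, this double integral is at most $\int\sup_x|k(x,z)|\,dz$ in absolute value. For $a_j=a\varphi_j$, integration by parts gives
\begin{equation}\label{eq:kernel}
|\check a_j|+|\nabla_x\check a_j|+e^{-j}|\nabla_z\check a_j|\le C\|a\|_*\,e^{jd}(1+e^j|z|)^{-d-3}.
\end{equation}

Expanding the square shows that $\int a_j\,d\mu^j_\phi$ is the same double integral, with kernel
\[
\int\check a_j(x-y,z)\,w_j(y)\,w_j(y+z)\,dy .
\]
Here $|y|\le e^{-j/2}$, and $|1-\int w_j(y)w_j(y+z)\,dy|\le Ce^{j/2}|z|$. So \eqref{eq:kernel} gives
\[
\Big|\int a_j\,d\mu^j_\phi-W_\phi(a_j)\Big|\le C\|a\|_*e^{-j/2}.
\]
For a product symbol, $W_\phi(\alpha a)=\int\alpha\phi\,\overline{a(D)\phi}\,dx$. Taking the symbol $1$ and summing over $j$ gives $\mu_\phi(Z)\le C$, which completes (i). Summing over $j$ also gives, for compactly supported $a$ with support in $\{r\ge t\}$, $t\ge0$,
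\begin{equation}\label{eq:W}
\Big|\int a\,d\mu_\phi-W_\phi(a)\Big|\le C\|a\|_*e^{-t/2}.
\end{equation}
In the same way, (iii) holds for smooth symbols, with error $C\|\alpha a\|_*e^{-t/2}$.

\subsection{Change of variables}

Let $K=K(F)$, and lift $F$ to $\R^d$. Since $F$ preserves volume, $W_{\Lc_F\phi}(a_j)$ and $W_\phi(a_j\circ\Phi_F)$ are double integrals against $\phi(x)\overline{\phi(x+z)}$ with the respective kernels
\[
\check a_j\big(F(x),F(x+z)-F(x)\big)\qquad\text{and}\qquad\check a_j\big(F(x),D_xF\,z\big).
\]
The two second arguments have length at least $|z|/K$, and differ by at most $K|z|^2/2$. For $|z|\le K^{-2}/2$, the segment joining them stays at distance at least $|z|/(2K)$ from the origin, and we use the bound on $\nabla_z\check a_j$ in \eqref{eq:kernel}. For larger $z$ we bound the two kernels separately. Integrating in $z$ gives
\[
|W_{\Lc_F\phi}(a_j)-W_\phi(a_j\circ\Phi_F)|\le CK^C\|a\|_*e^{-j}.
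\]

Let $a$ be supported in $\{r\ge t\}$. If $t\le3+\log K$, then (iv) follows from (i). Otherwise, apply \eqref{eq:W} to $a_j$ and to $a_j\circ\Phi_F$, noting that the latter is supported in $\{r\ge j-1-\log K\}$. Summing over $j\ge t-1$ proves (iv) for smooth symbols, with error $CK^C\|a\|_*e^{-t/2}$.

\subsection{Lipschitz symbols}

Let $a$ be Lipschitz and $0<\delta\le\frac12$. Average $a(x,\cdot)$ against a smooth bump on the ball of radius $\delta|\xi|$ about $\xi$. The result $a^\delta$ is supported in $\{r\ge t-1\}$, is a product symbol if $a$ is, and satisfies
\[
|a-a^\delta|\le C\delta\|a\|_{\Lip},\qquad\|a^\delta\|_*\le C\delta^{-d-4}\|a\|_{\Lip}.
\]
Apply the estimates above to $a^\delta$, and bound the contribution of $a-a^\delta$ by (i). Choosing $\delta^{d+5}=e^{-t/2}$ for large $t$ gives (iii) and (iv) with $\vartheta=1/(2d+10)$. For bounded $t$ they follow from (i). \qed

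\end{document}
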